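\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{A local formula for the Pontrjagin classes, computable in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rational Pontrjagin classes of a triangulated manifold are expressed in terms of the links of its simplices, with no additional structure. The formula is given first as an integral over a cube, and then in a rational form that can be evaluated in polynomial time in each fixed degree. Both come from a vector bundle built from the face ring.
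\end{abstract}

\maketitle

\section{Introduction}

A triangulation of a manifold $X$ determines its rational Pontrjagin classes \cite{T}, and it is an old problem to read off cycles for them from the triangulation. The formula of Gelfand and MacPherson \cite{GM} does this in all degrees, given a \emph{fixing cycle}. They construct one from a smoothing of $X$. Abawonse and Anderson \cite{AA}, who worked out the proof in that case, were unable to verify the formula for other fixing cycles.

In this paper we remove the fixing cycle and the smoothing. Our formulas hold for every triangulated manifold, and indeed for every simplicial rational homology manifold. The coefficient of a simplex depends only on the isomorphism class of its oriented link. Theorem 1 gives the Hirzebruch class $\cL_k$ by integrating the Chern--Weil form of one explicit matrix over a $4k$-dimensional cube. Theorem 2 replaces the integral by a finite count. It gives, for every polynomial in the Pontrjagin classes, a \emph{rational} formula that a deterministic algorithm evaluates in time \emph{polynomial in the size of the link}.

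The proof has two parts. The face ring of a colored $4k$-manifold gives a vector bundle over $S^{4k}$ whose Chern character is a fixed multiple of the signature, and which splits, on each side of a cube, into pieces belonging to the vertices. Then the Chern character is computed by counting eigenvectors, in a way that can be made additive over these pieces.

Levitt and Rourke \cite{LR} proved that local formulas exist. For $p_1$ there are explicit ones, due to Gabrielov, Gelfand and Losik \cite{GGL} and to Gaifullin \cite{G1}; the latter requires reducing each link by bistellar moves. Cheeger's formula \cite{C} is local and holds in all degrees, but it uses the spectrum of a differential operator and is not known to be rational. The closest earlier result is Gaifullin's \cite{G2}, which gives rational local formulas in all degrees for all combinatorial manifolds, by a construction that he describes as very inefficient. We know of no earlier local formula with a proved polynomial running time, and of no earlier polynomial-time algorithm for the higher classes.

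\section{Review of homology manifolds and face rings}

Complexes are finite and contain the empty face. Maximal faces are called \emph{facets}, and $K'$ is the barycentric subdivision of $K$. Throughout, $k\ge1$, $n=4k$ and $r=2k$.

\begin{definition}
A \emph{homology $m$-manifold} is a simplicial complex in which the link of every nonempty face $\sigma$ has the rational homology of $S^{m-|\sigma|}$. It is a \emph{homology sphere} if it has the rational homology of $S^m$.
\end{definition}

Every triangulation of a closed manifold is a homology manifold, and links in a homology manifold are homology spheres. If $X$ and $\sigma$ are oriented, we orient $\lk\sigma$ so that $\sigma*\lk\sigma$ has the orientation of $X$.

An oriented homology $m$-manifold has classes $\cL_k(X)\in H^{4k}(X;\Q)$ with the following properties \cite{T}, \cite[\S20]{MS}.
\begin{itemize}
\item[(T1)] If $m\ge 8k+2$, then $\cL_k(X)$ is the unique class such that
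$\langle \cL_k(X)\smile g^*u,[X]\rangle=\sign g^{-1}(y)$
for every piecewise linear map $g\colon X\to S^{m-4k}$. Here $u$ is the orientation class of the sphere and $y$ is a generic point.
\item[(T2)] $\cL_k(S^1\times X)$ is the pullback of $\cL_k(X)$.
\end{itemize}
The rational Pontrjagin classes are defined from these by inverting Hirzebruch's polynomials. So every polynomial in the $p_i$ is a polynomial in the $\cL_k$.

\begin{definition}
Let $f$ be a function on isomorphism classes of oriented homology $(n-1)$-spheres with $f(-L)=-f(L)$. Put
\[
z_f(X)=\sum_{\operatorname{codim}\sigma=n}f(\lk\sigma)\,\sigma .
\]
We call $f$ a \emph{local formula} for a polynomial $P$ in the Pontrjagin classes if, for every oriented homology manifold $X$ of dimension at least $n$, the chain $z_f(X)$ is a cycle representing $P(X)\frown[X]$.
\end{definition}

A homology manifold $K$ is \emph{colored} by a linearly ordered set $C$ if its vertices are labelled by $C$ so that each facet has exactly one vertex of each color. Write $c(\sigma)$ for the set of colors of $\sigma$. Links inherit colorings, and a barycentric subdivision is colored by dimension. If $K$ is oriented, a facet $\omega$ has a sign $\varepsilon(\omega)=\pm1$, which compares the order of the colors with the orientation. For each color $j$ there is exactly one facet that differs from $\omega$ only in the vertex of color $j$, and it has the opposite sign. In a homology sphere any two facets are joined by a chain of such steps.

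We need one fact from commutative algebra \cite[Chapters II and III]{S}. Let $L$ be a colored homology sphere. Let $A(L)$ be the quotient of its face ring over $\R$ by the sums $\sum_{c(v)=j}e_v$, $j\in C$, where $e_v$ is the variable of the vertex $v$.
\begin{itemize}
\item[(S)] $A(L)$ is a Poincar\'e duality algebra with top degree $|C|$, and its dimension is the number of facets of $L$.
\end{itemize}
Two variables of the same color, equal or not, have product zero in $A(L)$. So $A(L)$ is spanned by the monomials $e_\sigma=\prod_{v\in\sigma}e_v$, $\sigma\in L$. In the top degree, $e_\omega$ is $\varepsilon(\omega)$ times a fixed generator.

\section{The formula}

Let $K$ be an oriented homology manifold colored by $C$. For $x\in\R^C$ and $J\subseteq C$, write $x^J=\prod_{j\in J}x_j$.

\begin{definition}
The symmetric matrices $G(x)$ and $M(x)$ have their rows and columns indexed by all the faces of $K$. They are
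\[
G(x)_{\sigma\tau}=
\begin{cases}
\varepsilon(\sigma\cup\tau)\,x^{c(\sigma\cap\tau)}&\text{if $\sigma\cup\tau$ is a facet},\\
0&\text{otherwise},
\end{cases}
\qquad M(x)=Y(x)G(x)Y(x),
\]
where $Y(x)$ is diagonal with entries $Y(x)_{\sigma\sigma}=\prod_{j\notin c(\sigma)}(1-x_j^2)$.
\end{definition}

Let $E_x=\R^K/\ker G(x)$, with the nondegenerate form $\langle\ ,\ \rangle$ induced by $G(x)$. Write $[\sigma]\in E_x$ for the class of the basis vector $\sigma$.

We record three identities. If $t\in(\R^\times)^C$ and $T=\operatorname{diag}(t^{c(\sigma)})$, then
\begin{equation}\label{torus}
G(tx)=(t^C)^{-1}\,T\,G(x)\,T .
\end{equation}
Next, let $b_\omega$ be the vector with entry $x^{c(\sigma)}$ at each $\sigma\subseteq\omega$ and $0$ elsewhere. The signs of the facets containing a nonmaximal face cancel in pairs, so
\begin{equation}\label{loc}
x^C\,G(x)=\sum_{\omega\text{ facet}}\varepsilon(\omega)\,b_\omega b_\omega^{\mathsf T}.
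\end{equation}
Finally,
\begin{equation}\label{rel}
\sum_{c(v)=j,\ \rho\cup v\in K}[\rho\cup v]=x_j[\rho]\qquad\text{if }j\notin c(\rho).
\end{equation}
Indeed, the difference of the two sides, as a vector in $\R^K$, is orthogonal to every $b_\omega$. So it lies in $\ker G(x)$ when $x^C\neq0$, and for all $x$ by continuity.

\begin{proposition}\label{rank}
Suppose that $K$ is a homology sphere or that $x\ne0$. Then the rank of $G(x)$ is the number of facets of $K$. If $x\in[-1,1]^C$, then $M(x)$ has the same rank, and $v\mapsto[Y(x)v]$ maps its positive eigenspace isomorphically onto a maximal positive subspace of $E_x$.
\end{proposition}

\begin{proof}
By \eqref{loc} and continuity, the rank is at most the number of facets. If $K$ is a homology sphere, $G(0)$ is the matrix of the duality pairing of $A(K)$ on the spanning set $\{e_\sigma\}$, so (S) gives equality at $0$. Equality then holds near $0$, and everywhere by \eqref{torus}.

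If $K$ is arbitrary and $x_i\neq0$, consider the principal submatrix on the faces that contain the color $i$. It is the direct sum of the matrices $\pm x_iG_{\lk v}$ over the vertices $v$ of color $i$. By the first case it already has the required rank.

By \eqref{rel}, $E_x$ is spanned by the faces containing all the colors $j$ with $|x_j|=1$. These are the faces with $Y_{\sigma\sigma}\ne0$. So $v\mapsto[Yv]$ is onto, and $M$ is the pullback of the form of $E_x$.
\end{proof}

The \emph{positive eigenspace} here is the sum of the eigenspaces with positive eigenvalue. Let $\Pi(x)$ be the orthogonal projection onto it. If $K$ is a homology sphere, $M$ has constant rank, so $\Pi$ is smooth on the closed cube.

\begin{definition}
For an oriented colored homology $(4k-1)$-sphere $L$, put
\[
\eta(L)=\frac{2\,(-1)^k}{(2k)!\,(4\pi)^{2k}}\int_{[-1,1]^{4k}}\tr\bigl(\Pi\,(d\Pi)^{4k}\bigr).
\]
\end{definition}

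Thus $\eta(L)$ is $2^{1-r}$ times the integral of the Chern character form of the image of $\Pi$. Reversing the orientation of $L$ changes $M$ to $-M$. By \eqref{torus}, so does the reflection $x_1\mapsto-x_1$, up to conjugation by a constant diagonal matrix of signs. Hence $\eta(-L)=-\eta(L)$.

\begin{theorem}\label{one}
For every oriented homology manifold $X$ of dimension at least $4k$, the chain
\[
\sum_{\operatorname{codim}\sigma=4k}\eta\bigl((\lk\sigma)'\bigr)\,\sigma
\]
is a cycle representing $\cL_k(X)\frown[X]$ in real homology.
\end{theorem}

\begin{remark}
For $k=1$ the theorem says that $p_1$ is represented by the cycle with coefficients $-\frac{3}{16\pi^2}\int\tr(\Pi\,(d\Pi)^4)$. In general $\eta$ plays the part of the eta invariant in \cite{C}. The operator is now a matrix whose size, for fixed $k$, is proportional to the size of the link.
\end{remark}

The proof occupies \S4 and \S5.

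\section{Construction of the signature bundle}

In this section $X$ is an oriented homology $n$-manifold, not necessarily connected, colored by $I=\{0,\dots,n\}$. By Proposition \ref{rank}, the spaces $E_x$ form a vector bundle with a nondegenerate form over $\R^I\setminus0$. Split it into definite subbundles, $E=E^+\oplus E^-$. Chern characters of real bundles are those of their complexifications. The unit sphere $S^n$ is oriented with the outward normal first.

\begin{proposition}\label{chern}
$\langle\ch E^+,[S^n]\rangle=2^r\sign X$.
\end{proposition}

\begin{proof}
\emph{Step 1: a subbundle made from the middle cohomology.}
Let $a$ be a real alternating $r$-cocycle on $X$, and let $e_0,\dots,e_n$ be the basis of $\R^I$. Define a linear map $\Phi_a\colon\bigwedge^{r+1}\R^I\to E_x$ by
\[
\Phi_a(e_{j_0}\wedge\dots\wedge e_{j_r})=\sum a(v_0,\dots,v_r)\,[\{v_0,\dots,v_r\}],
\]
summed over the faces with $c(v_0)=j_0,\dots,c(v_r)=j_r$. Let $\iota_x$ be contraction with $x$. We claim that
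\begin{equation}\label{cup}
\langle\Phi_a\alpha,\Phi_b\beta\rangle=\langle a\smile b,[X]\rangle\,\det(\alpha\wedge\iota_x\beta).
\end{equation}
For basis elements, both sides vanish unless all the colors occur. So let
\[
\alpha=e_{j_1}\wedge\dots\wedge e_{j_r}\wedge e_i,\qquad
\beta=e_i\wedge e_{l_1}\wedge\dots\wedge e_{l_r},
\]
where $(j_1,\dots,j_r,i,l_1,\dots,l_r)$ is a permutation of $I$, of sign $\delta$. The determinant is $\delta x_i$. The left side is $\delta x_i$ times the Alexander--Whitney expression for $\langle a\smile b,[X]\rangle$ in this order of the colors. This proves \eqref{cup}.

Now let $x$ be a unit vector, so that $x^\perp=T_xS^n$. We have
\[
\textstyle\bigwedge^{r+1}\R^I=\bigl(x\wedge\bigwedge^rx^\perp\bigr)\oplus\iota_x\bigwedge^{r+2}\R^I .
\]
By \eqref{rel} and the cocycle condition, $\Phi_a$ kills the second summand. On the first, $\det(\alpha\wedge\iota_x\beta)$ is the wedge pairing of $\bigwedge^rx^\perp$. Fix a complement $H$ to the coboundaries in the $r$-cocycles. By \eqref{cup} and Poincar\'e duality, the images of the $\Phi_a$ with $a\in H$ span a nondegenerate subbundle $V\subseteq E|S^n$, and there is an isometry
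\[
\textstyle V\cong H^r(X;\R)\otimes\bigwedge^rTS^n .
\]

\emph{Step 2: an isotropic subspace.}
Let $F_x\subseteq E_x$ be the span of the faces with at most $r$ vertices. Two such faces cannot cover a facet, so $F_x$ is isotropic.

Let $J$ be a set of $r+1$ colors and let $a$ be an $r$-cochain. Put $a_J=\sum_{c(\sigma)=J}a(\sigma)[\sigma]$, with $\sigma$ oriented by its colors. A face $\tau$ with at most $r$ vertices is orthogonal to $a_J$ unless $c(\tau)=I\setminus J$, and in that case
\begin{equation}\label{link}
\langle a_J,[\tau]\rangle=\pm a([\lk\tau]).
\end{equation}
The cycle $\lk\tau$ bounds in $X$, so this vanishes if $a$ is a cocycle. Hence $F_x\perp V_x$.

\emph{Step 3: $F_x$ has half the dimension of $V_x^\perp$.}
Since $F_x$ is isotropic, its dimension is at most half. This dimension is the rank of a set of rows of $G(x)$. So it is lower semicontinuous, and by \eqref{torus} it is unchanged by scaling the coordinates. Every $x\ne0$ can be scaled to approach some $e_i$. It is therefore enough to treat $x=e_i$, and to show there that $F^\perp\subseteq F+V$.

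For $B\subseteq I\setminus i$, let $E_B$ be spanned by the faces with colors $B$ or $B\cup i$. By \eqref{rel}, those with colors $B\cup i$ suffice. At $x=e_i$ the form pairs $E_B$ only with $E_{B^*}$, where $B^*$ is the complement of $B$ in $I\setminus i$. So $E=\bigoplus E_B$, and $F$ and $F^\perp$ split accordingly. If $|B|<r$, then $E_B\subseteq F$. Consequently $F^\perp$ has no component with $|B|>r$.

It remains to consider an element $a_J\in F^\perp$ with $J=B\cup i$ and $|B|=r$. Regard $a$ as a top-dimensional cochain on the subcomplex $X_J$ of faces with colors in $J$. By \eqref{link}, it vanishes on $\lk\tau$ whenever $c(\tau)=I\setminus J$.

The subcomplex $X_J$ is a deformation retract of $X\setminus X_{I\setminus J}$. Up to homotopy, $X$ is obtained from this space by adding the dual cells of the faces of $X_{I\setminus J}$. These are cones on homology spheres. They have dimension at least $r+1$, with equality exactly when $c(\tau)=I\setminus J$, and the boundary of such a cell is homologous to $\lk\tau$ in $X\setminus X_{I\setminus J}$. So these links span the kernel of $H_r(X_J)\to H_r(X)$. It follows that $a$ is the restriction of a cocycle $h+\delta b$ of $X$, with $h\in H$. Now $h_J\in V$, and \eqref{rel} gives $(\delta b)_J\in F$.

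\emph{Step 4: the Chern character.}
By Step 3, $F$ is an isotropic subbundle of half rank in $V^\perp$. It projects isomorphically onto both the positive and the negative part of $V^\perp$. So in $KO(S^n)$,
\[
\textstyle[E^+]-[E^-]=\sign X\cdot\bigl([\bigwedge^+]-[\bigwedge^-]\bigr),
\]
where $\bigwedge^\pm$ are the self-dual and anti-self-dual parts of $\bigwedge^rTS^n$. The computation of the symbol of the signature operator \cite[\S6]{AS} gives $\ch\bigwedge^+-\ch\bigwedge^-=2^re(TS^n)$, which evaluates to $2^{r+1}$. By \eqref{torus}, a coordinate reflection of $S^n$ interchanges $E^+$ and $E^-$. So $\langle\ch E^-,[S^n]\rangle=-\langle\ch E^+,[S^n]\rangle$, and the result follows.
\end{proof}

\begin{remark}
Formula \eqref{loc} is the localization pairing on piecewise polynomials, as in \cite{B}. Cohomology tensored with an exterior power was found inside quotients of face rings by Novik and Swartz \cite{NS}. The form on $\bigwedge^rTS^n$ is a real version of the one that Balmer and Gille \cite{BG} obtain by cutting the Koszul complex in half.
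\end{remark}

Now replace the sphere by the boundary of the cube $[-1,1]^I$.

\begin{proposition}\label{sides}
On the side $x_i=s$, where $s=\pm1$, put $\delta=(-1)^is$. The boundary orientation of this side is $\delta$ times its coordinate orientation. On it, the rows of $M_X$ for faces without the color $i$ vanish, and the rest of $M_X$ is $\bigoplus_{c(v)=i}M_{\delta\lk v}$. Moreover,
\[
\sign X=\sum_v\eta(\lk v).
\]
\end{proposition}

\begin{proof}
The statement about orientations is standard. The statements about $M_X$ follow from $1-x_i^2=0$ and $\varepsilon_X(v\cup\omega)=(-1)^i\varepsilon_{\lk v}(\omega)$.

By Proposition \ref{rank}, $\Pi_X$ is continuous on the boundary of the cube and smooth on each side, and its image is isomorphic to $E^+$. So $\langle\ch E^+,[S^n]\rangle$ is the sum over the sides of the integrals of the Chern character form. Since $\eta$ is odd, each of the two sides $x_i=\pm1$ contributes $2^{r-1}\sum_{c(v)=i}\eta(\lk v)$. Now apply Proposition \ref{chern}.
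\end{proof}

\section{From signatures to Pontrjagin classes}

For combinatorial manifolds, the passage from signatures to $\cL$-classes and the existence of a product of local formulas are in \cite{G1,G2}. We give proofs, since we need homology manifolds and a bound on the running time.

\begin{proposition}\label{thom}
Let $f$ be a real function on isomorphism classes of oriented colored homology $(n-1)$-spheres, with $f(-L)=-f(L)$. Suppose that $\sum_vf(\lk v)=\sign X$ for every oriented colored homology $n$-manifold $X$. Then $L\mapsto f(L')$ is a local formula for $\cL_k$.
\end{proposition}

\begin{proof}
Write $z(X)$ for the associated chain, and let $m=\dim X$.

\emph{Step 1.} Let $Z$ be a polyhedral complex whose cells are products of simplices and whose subdivision $Z'$ is an oriented homology $n$-manifold. Then
\begin{equation}\label{cells}
\sign Z=\sum_{v\text{ vertex of }Z}f((\lk v)').
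\end{equation}
To see this, apply the hypothesis to $Z'$. The link of the barycenter of a cell $\gamma$ has $(\partial\gamma)'$ as a join factor. If $\dim\gamma>0$, a reflection of $\gamma$ gives an automorphism of this link that preserves colors and reverses orientation. So $f$ vanishes on it.

\emph{Step 2.} If $\tau$ has codimension $n+1$, its coefficient in $\partial z(X)$ is $\pm\sign\lk\tau=0$, by \eqref{cells}. So $z(X)$ is a cycle.

\emph{Step 3.} Let $W$ be a triangulation of $[0,1]\times X$, and let $z(W)$ be the corresponding sum over the simplices not in $\partial W$. We claim that $\partial z(W)$ is homologous in $\partial W$ to $z(\partial W)$.

Form $\widehat W$ by attaching a cone on $\partial W$ with apex $w$, so that $[\widehat W]=[W]-w*[\partial W]$. Every nonempty face other than $w$ has a homology sphere as its link. So $z(\widehat W)$ is defined, and
\[
z(\widehat W)=z(W)+b-w*z(\partial W)
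\]
with $b$ a chain in $\partial W$. By Step 2, $\partial z(\widehat W)$ has no terms in $W$. Hence $\partial z(W)+\partial b=z(\partial W)$, as claimed.

Taking $W$ with $X$ at one end and a subdivision of $X$ at the other, we see that the class of $z(X)$ is invariant under subdivision. Gluing the ends of a sufficiently fine $W$, we see that the class of $z(S^1\times X)$ maps to that of $z(X)$ under
\[
H_{m-n+1}(S^1\times X)\to H_{m-n+1}(S^1\times X,\ \mathrm{pt}\times X)\cong H_{m-n}(X).
\]
By (T2), the assertion for $S^1\times X$ implies the assertion for $X$. So we may assume $m\ge8k+2$.

\emph{Step 4.} Let $g\colon X\to S^{m-n}$ be piecewise linear, and subdivide so that $g$ is simplicial. Let $y$ be interior to a facet $\Delta$ of the sphere. The cells of $Z=g^{-1}(y)$ are products of simplices, one for each simplex of $X$ that maps onto $\Delta$. Its vertices correspond to the $(m-n)$-simplices $\sigma$ that map onto $\Delta$. If $\sigma$ is oriented by $\Delta$, the oriented link of the vertex is $\lk\sigma$. So \eqref{cells} gives $\langle g^*u,z(X)\rangle=\sign Z$, and (T1) completes the proof.
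\end{proof}

Theorem \ref{one} follows from Propositions \ref{sides} and \ref{thom}.

\begin{proposition}\label{product}
Local formulas $f_1,\dots,f_s$ for $P_1,\dots,P_s$ determine a local formula for $P_1\cdots P_s$. If the $f_j$ are rational and computable in polynomial time, so is the new formula.
\end{proposition}

\begin{proof}
The fundamental chains of the dual cells $\sigma^*$ span a subcomplex $\mathcal D$ of $C_*(X';\Q)$ with the same homology. By Poincar\'e duality, a local formula $f$ for $P$ is the same as a cocycle $\sigma^*\mapsto f(\lk\sigma)$ on $\mathcal D$ representing $P(X)$. The subcomplex $\mathcal D(\sigma)$ spanned by the $\tau^*$ with $\tau\supseteq\sigma$ computes the homology of a cone, so it is acyclic.

Define a chain map $\alpha\colon C_*(X';\Q)\to\mathcal D$ by induction on dimension. For a simplex $\gamma=(\sigma_0\subset\dots\subset\sigma_j)$, let $\alpha(\gamma)$ be the $j$-chain in $\mathcal D(\sigma_0)$ with boundary $\alpha(\partial\gamma)$ whose coefficients have the least sum of squares. For $j=0$, require instead that the coefficients add up to $1$. (This way of making a canonical rational choice is used in \cite{GM}.) By acyclic carriers, $\alpha|\mathcal D$ is homotopic to the identity.

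So the Alexander--Whitney product of the cocycles $f_j\circ\alpha$ on $X'$ represents $P_1\cdots P_s$. Its value on $\sigma^*$ depends only on the oriented link of $\sigma$. It is found from polynomially many values of the $f_j$ by a bounded number of rounds of linear algebra over $\Q$, on matrices of polynomial size.
\end{proof}

\section{A rational form of Chern--Weil theory}

We now count eigenvectors of $M$ that satisfy $r$ linear conditions. This requires some auxiliary choices. As in \cite{GGL}, we remove them by averaging, here in such a way that only boundedly many choices matter at a time.

Let $\Lambda=(L_1,\dots,L_m)$ be a list of oriented homology $(n-1)$-spheres colored by $\{1,\dots,n\}$. A \emph{face} of $\Lambda$ is a face of one of its members; in particular there are $m$ empty faces. Let $d$ be the number of faces and let $M=\bigoplus M_{L_a}$.

For each face $\rho$, choose a facet containing it, the \emph{root} of $\rho$. A word in the colors outside $c(\rho)$ describes a path of adjacent facets starting at the root, and every facet containing $\rho$ is reached in this way. Order these facets by the first word that reaches them, comparing words by length and then lexicographically. Order the faces $\sigma\supseteq\rho$ by the first facet that contains them, breaking ties lexicographically by $c(\sigma)\setminus c(\rho)$. Let $\nu_\rho(\sigma)\in\{1,2,\dots\}$ be the position of $\sigma$. This numbering depends only on the colored link of $\rho$ and on the root.

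Give each face $\rho$ its own \emph{parameters}: a complex polynomial $q_\rho$ of degree at most $r+1$, and complex numbers $\zeta_{\rho1},\dots,\zeta_{\rho r}$. For $x\in[-2,2]^n$, let $\bar x$ be the nearest point of $[-1,1]^n$, and put
\[
s_j=|x_j-\bar x_j|,\qquad
\varphi_\rho(x)=\prod_{j\in c(\rho)}s_j\prod_{j\notin c(\rho)}(1-s_j).
\]
Define a diagonal matrix $D(x)$ and row vectors $u_1(x),\dots,u_r(x)$ by
\[
D(x)_{\sigma\sigma}=1+\sum_{\rho\subseteq\sigma}\varphi_\rho(x)\,q_\rho(\nu_\rho(\sigma)),
\qquad
u_j(x)_\sigma=\sum_{\rho\subseteq\sigma}\varphi_\rho(x)\,\zeta_{\rho j}^{\,\nu_\rho(\sigma)}.
\]
Here $\rho$ and $\sigma$ belong to the same member of $\Lambda$. The parameters are \emph{admissible} if the diagonal entries of $D$ have positive real part for all $x$. The hyperplanes $x_j=\pm1$ cut the cube into $3^n$ \emph{boxes}, on each of which $M(\bar x)$, $D$ and $u_j$ are polynomial.

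\begin{definition}
A \emph{solution} is a point $(x,\lambda,[v])$ of $[-2,2]^n\times\{\re\lambda>0\}\times\C P^{d-1}$ such that
\begin{equation}\label{system}
\bigl(M(\bar x)-\lambda D(x)\bigr)v=0,\qquad u_1(x)v=\dots=u_r(x)v=0 .
\end{equation}
\end{definition}

The solutions are the zeros of a section of $\mathcal O(1)^{\oplus(d+r)}$ over an oriented manifold of dimension $2(d+r)$. So an isolated interior solution has a local degree.

\begin{proposition}\label{generic}
For admissible parameters the solutions form a compact set, locally uniformly in the parameters. For admissible parameters outside a semialgebraic set with empty interior, the following hold.
\begin{enumerate}
\item The corank of $M-\lambda D$ is at most $r+1$ for all $x$ and all $\lambda\ne0$.
\item There are finitely many solutions, and none lies over the boundary of a box.
\end{enumerate}
\end{proposition}

\begin{proof}
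If $Mv=\lambda Dv$ with $v\ne0$, then $\lambda\,v^*Dv$ is real and $\re v^*Dv>0$. So $\lambda$ is not a nonzero imaginary number. If $Mv=0$ and $Mw=Dv$, then $v^*Dv=v^*Mw=0$, so $v=0$. Hence the eigenvalue $0$ of $D^{-1}M$ is semisimple, and its multiplicity is constant by Proposition \ref{rank}. The other eigenvalues therefore stay in a compact set off the imaginary axis. This proves the first assertion.

Fix $x$ and $\lambda\neq0$, and let $J=\{j:s_j>0\}$. The rows of $M$ vanish unless $c(\sigma)\supseteq J$, so we may restrict $M-\lambda D$ to those faces without changing its kernel. Each of them contains exactly one face $\rho$ with $c(\rho)=J$, and $\varphi_\rho(x)$ has the same nonzero value for all these $\rho$.

Vary only the $q_\rho$ with $c(\rho)=J$. The matrix is a constant plus a nonzero multiple of $\operatorname{diag}(q_\rho(\nu_\rho(\sigma)))$. For $1\le e\le r+2$, consider the complex algebraic set on which its corank is at least $e$. In every direction at infinity of this set, at least $e$ of the numbers $q_\rho(\nu_\rho(\sigma))$ vanish. Any $e$ of these numbers are independent linear functions of the parameters, by Lagrange interpolation. So the set has complex codimension at least $e$. Since $(x,\lambda)$ has only $2r+2$ real coordinates, the case $e=r+2$ gives (1).

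Where the corank is exactly $e\le r+1$, the point $[v]$ ranges over $\C P^{e-1}$. For fixed $v$, the function $u_j(x)v$ is a nonconstant polynomial in the variables $\zeta_{\rho j}$, and different $j$ use different variables. Thus for fixed $(x,\lambda)$, the pairs consisting of parameters and a solution $[v]$ form a set whose complex dimension is less than that of the parameter space by at least $e-(e-1)+r=r+1$. Letting $(x,\lambda)$ vary adds $2r+2$ real dimensions, or $2r+1$ over the boundaries of the boxes. This gives (2).
\end{proof}

Call parameters \emph{generic} if they are admissible and satisfy (1) and (2). The \emph{count} over a box, or over a union of boxes, is then the sum of the local degrees of the solutions over it. It is a relative Euler number. So it extends to a locally constant function on the open semialgebraic set of admissible parameters with no solution over the boundary of a box.

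Choose a linear order of the faces. List the real and imaginary parts of all the parameters as $t_1,t_2,\dots$, face by face in this order, using a fixed pattern within each face. A property holds \emph{eventually} if it holds for all small enough $t_1>0$, then for all $t_2>0$ small enough in terms of $t_1$, and so on. In a finite semialgebraic partition of the parameter space, exactly one piece contains the parameters eventually, and it has nonempty interior. So the parameters are eventually generic, and each count has an eventual value. If a count involves only some of the faces, its eventual value depends only on their roots and their relative order.

\begin{definition}
Let $\overline N(\Lambda)\in\Q$ be the mean, over all choices of roots and all linear orders of the faces, of the eventual count over $[-2,2]^n$. Write $mL$ for the list of $m$ copies of $L$, and put
\[
\ell(L)=\frac1{2^r\,r!}\sum_{m=1}^{r+1}\frac{(-1)^{m-1}}{m}\binom{r+1}{m}
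\Bigl(\overline N(mL)-\overline N(m(-L))\Bigr).
\]
\end{definition}

Clearly $\ell$ is a rational invariant of the oriented colored sphere $L$, and $\ell(-L)=-\ell(L)$.

\begin{theorem}\label{two}
The function $L\mapsto\ell(L')$ is a local formula for $\cL_k$. For fixed $k$, a deterministic algorithm computes it in time polynomial in the number of faces of $L$. More generally, every homogeneous rational polynomial of positive degree in the Pontrjagin classes has a rational local formula computable in polynomial time.
\end{theorem}

For the proof we need two properties of the count. Suppose that over a union of boxes $M$ is block diagonal for some partition of the faces. For a set $B$ of blocks, let $N(B)$ be the count for the system \eqref{system} restricted to the coordinates in these blocks, with $N(\emptyset)=0$. Put
\[
w(B)=\sum_{B_1\subseteq B}(-1)^{|B\setminus B_1|}N(B_1).
\]

\begin{proposition}\label{cluster}
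For generic parameters, $w(B)=0$ if $|B|>r+1$. Hence the full count is $\sum_{1\le|B|\le r+1}w(B)$.
\end{proposition}

\begin{proof}
A solution of a restricted system extends by zero to a solution of the full system. The solutions over a point $z=(x,\lambda)$ form a projective space, so there is at most one. Let $\mu_z(B)$ be its local degree for the system restricted to $B$, or $0$ if that system has none. Let $S(z)$ be the set of blocks on which $M-\lambda D$ is singular at $z$. By (1), $|S(z)|\le r+1$.

Near $z$, the equations of a block outside $S(z)$ are an invertible complex linear system in the coordinates of that block. Eliminating them does not change a local degree, so $\mu_z(B)=\mu_z(B\cap S(z))$. The alternating sum of the $\mu_z(B_1)$ therefore vanishes unless $B\subseteq S(z)$. Now sum over $z$. The last assertion is M\"obius inversion.
\end{proof}

\begin{proposition}\label{count}
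Let $X$ be an oriented homology $n$-manifold colored by $I=\{0,\dots,n\}$. Let $\Lambda_i$ be the list of the links of its vertices of color $i$. Then
\[
\sum_{i\in I}\bigl(\overline N(\Lambda_i)-\overline N(-\Lambda_i)\bigr)=2^r\,r!\,\sign X .
\]
\end{proposition}

\begin{proof}
Choose roots and parameters for the faces of $X$. Write down \eqref{system} by the same formulas, with $M=M_X$ and with $x$ in the boundary of $[-2,2]^I$. On a side $x_i=\pm2$, the function $\varphi_\rho$ vanishes unless $\rho$ contains the color $i$. The coordinates $v_\sigma$ with $i\notin c(\sigma)$ are forced to be zero and may be eliminated. By Proposition \ref{sides}, what remains on the two sides is the system for $\Lambda_i$, with the standard orientation, and the system for $-\Lambda_i$, with the opposite one. Uniformly distributed roots and orders for $X$ induce uniformly distributed ones for these lists. So it suffices to show that the total count is $2^rr!\sign X$ for all generic parameters.

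The total count is the Euler number of a section with compact zero set. Deform linearly $u_j$ to $0$ and $D$ to $1$, and then $M$ to $2\Pi-1$. The zeros stay in a compact set, in the first deformation by the argument of Proposition \ref{generic}. At the end they form the projective bundle $P(U)$, at $\lambda=1$, where $U$ is the complexified image of $\Pi$.

Along $P(U)$ the derivative of the section is complex linear and injective on the normal bundle. Its cokernel is $T_\pi\oplus\mathcal O(1)^{\oplus r}$, where $T_\pi$ is the tangent bundle along the fibers of the projection $\pi$ of $P(U)$. So the count is the integral over $P(U)$ of $e(T_\pi)h^r$, where $h=c_1(\mathcal O(1))$.

To compute $\pi_*(e(T_\pi)h^r)$ we may suppose, by the splitting principle, that $U$ is a sum of line bundles with first Chern classes $\xi_a$. A diagonal endomorphism with distinct eigenvalues gives a section of $T_\pi$ that vanishes transversally along the coordinate sections of $P(U)$. On these, $h=-\xi_a$. Since $r$ is even,
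\[
\pi_*\bigl(e(T_\pi)h^r\bigr)=\sum_a\xi_a^r=r!\,\ch_rU .
\]
The map $x\mapsto\bar x$ has degree one onto the boundary of $[-1,1]^I$. So Propositions \ref{rank} and \ref{chern} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
\emph{Locality.} We use the replica trick of statistical mechanics. Apply Proposition \ref{cluster} with the members of a list as blocks, and take means. This gives
\[
\overline N(\Lambda)=\sum_{B\subseteq\Lambda,\ 1\le|B|\le r+1}\overline w(B),
\]
where $\overline w(B)$ depends only on the isomorphism classes of the members of $B$.

Let $m\Lambda$ consist of $m$ copies of each member of $\Lambda$. A sublist with $j_a$ copies of $L_a$ can be chosen in $\prod_a\binom m{j_a}$ ways. So $\overline N(m\Lambda)$ is a polynomial in $m$ of degree at most $r+1$, without constant term. The product is divisible by $m^2$ if two of the $j_a$ are positive. Hence the linear coefficient of $\overline N(m\Lambda)$ is the sum of the linear coefficients of the polynomials $\overline N(mL_a)$. For any polynomial $Q$ of degree at most $r+1$ with $Q(0)=0$, interpolation gives
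\[
Q'(0)=\sum_{m=1}^{r+1}\frac{(-1)^{m-1}}m\binom{r+1}mQ(m).
\]
Now apply Proposition \ref{count} to $m$ disjoint copies of $X$, and compare the coefficients of $m$. We obtain $\sum_v\ell(\lk v)=\sign X$. By Proposition \ref{thom}, $L\mapsto\ell(L')$ is a local formula for $\cL_k$.

\emph{Reduction to boundedly many variables.} Fix $k$. Barycentric subdivision multiplies the number of faces by a bounded factor. So it suffices to compute $\overline N(\Lambda)$ in time polynomial in $d$, one box at a time.

Let $J$ be the set of colors $j$ with $|x_j|\ge1$ throughout the box. The faces that lack a color of $J$ have zero rows in $M$ and may be eliminated. On the remaining faces $M$ is block diagonal, with one block $\{\sigma\supseteq\rho\}$ for each face $\rho$ with $c(\rho)=J$. On this block, $D$ and the $u_j$ involve only the roots and parameters of the $2^{|J|}$ faces of $\rho$, because $s_j=0$ for $j\notin J$.

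By Proposition \ref{cluster}, the count over the box is an explicit integer combination of polynomially many counts $N(B)$ with $|B|\le r+1$. Each of these involves at most $2^n(r+1)$ faces. Its mean is therefore a mean over polynomially many choices of roots and boundedly many orders. It remains to compute one eventual value of one $N(B)$, and this involves only boundedly many parameters $t_1,\dots,t_b$.

\emph{Computing one count.} We use cylindrical algebraic decomposition \cite[Chapter 11]{BPR}. In a fixed number of variables, its running time is polynomial in the number, degrees and bit sizes of the input polynomials. It lists the points of a finite semialgebraic set and determines the signs of given polynomials at them. To find eventual answers, take $t_1,\dots,t_b$ as the first variables and choose the interval just above $0$ at each of these levels. Equivalently, treat the $t_j$ as successive infinitesimals.

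Let $A(x,\lambda)$ be the matrix of the restricted system. It has $d_1\le d$ columns and $d_1+r$ rows. Its entries are polynomials of polynomial degree and bit size in boundedly many real variables. So any minor of $A$, and also $\det(A^*A)$, can be computed in polynomial time by interpolation. The solutions correspond to the finitely many zeros of $\det(A^*A)$ with $x$ in the box and $\re\lambda>0$. List these zeros.

At such a zero $z$ the rank of $A$ is $d_1-1$. Find a minor of this size that is nonzero at $z$, by adjoining one row and one column at a time. The $r+1$ minors of size $d_1$ that border it define a polynomial map
\[
g\colon\R^{2r+2}\to\C^{r+1}.
\]
Use the rows of the chosen minor to eliminate $d_1-1$ coordinates of $v$, the last coordinate being set equal to $1$. The remaining equations are the components of $g$, up to nonvanishing complex factors. So the local degree of the solution is the local degree of $g$ at $z$.

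Adjoin further successive infinitesimals $\epsilon_0,\epsilon_1,\dots,\epsilon_{2r+2}$. The point $(\epsilon_1,\dots,\epsilon_{2r+2})$ is a regular value of $g$, by Sard's theorem. The local degree is the sum of the signs of the Jacobian of $g$ at the preimages of this point within distance $\epsilon_0$ of $z$. This is again a computation in boundedly many variables, so it takes polynomial time.

The last assertion of the theorem follows from Proposition \ref{product}.
\end{proof}

\begin{remark}
Theorem \ref{two} applies in particular to the classes $p_i$ and to the inverse classes $\tilde p_i$ of \cite{GM}. It also shows that the Pontrjagin numbers of triangulated manifolds of a fixed dimension can be computed in polynomial time. The exponent is large and grows with the degree of the class, and the algorithm uses real algebraic elimination as well as linear algebra. We do not know whether $\eta$ itself is rational, and we make no claim about the existence of fixing cycles.
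\end{remark}

\subsection*{Nonorientable manifolds}
An orientation of a dual cell $\sigma^*$ is the same as an orientation of $\lk\sigma$. So the cocycle $\sigma^*\mapsto f(\lk\sigma)$ is defined whether or not $X$ is orientable. Its pullback to the orientation double cover represents the required class, and pullback to a finite cover is injective on rational and real cohomology. Theorems \ref{one} and \ref{two}, read as formulas for cocycles on the dual cells, therefore hold for all homology manifolds.

\end{document}
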